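\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vol}{\mathrm{Vol}}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\step}[2]{\bigskip\noindent{\bf Step #1.} #2\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A holomorphic Reifenberg theorem]{A holomorphic Reifenberg theorem and the uniformization of almost Euclidean K\"ahler manifolds}
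\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove a holomorphic Reifenberg theorem for K\"ahler manifolds, with no assumption on the curvature. If all balls in a region are close to Euclidean balls in distance and in volume, then there are almost isometric holomorphic charts of a definite size. A complete K\"ahler manifold with this property at all scales is biholomorphic to $\C^{n}$, and its holomorphic functions of polynomial growth form a polynomial ring. If $n\geq2$ and the property holds only near infinity, then the manifold is a proper modification of $\C^{n}$. This removes the Ricci curvature bound from theorems of Liu-Sz\'ekelyhidi, and the decay assumptions from a theorem of Hein-LeBrun.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

A Riemann surface with a conformal metric which is bi-Lipschitz to the Euclidean plane is biholomorphic to $\C$. This classical consequence of the theory of quasiconformal maps involves no derivative of the metric. In higher dimensions, the standard geometric criteria for a complete K\"ahler manifold to be biholomorphic to $\C^{n}$ are instead stated in terms of curvature.

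Siu-Yau \cite{SY77} treated simply-connected manifolds whose sectional curvature is non-positive and decays faster than quadratically. Greene-Wu \cite{GW79} developed function theory on manifolds with a pole, and gave integral conditions on the radial curvature under which the exponential map is bi-Lipschitz. Mok-Siu-Yau \cite{MSY81} allowed small and rapidly decaying curvature of both signs, and Sugiyama \cite{Sugiyama85} assumed integral bounds on the radial and Ricci curvatures. For non-negative bisectional curvature and maximal volume growth we refer to Chau-Tam \cite{CT06}, Liu \cite{Liu19} and Lee-Tam \cite{LT20}. A solution of Yau's uniformization conjecture has been announced in \cite{OpenAI26}.

The result closest to the present paper concerns manifolds which are almost Euclidean.

\begin{theorem}[Liu-Sz\'ekelyhidi \cite{LS22}]\label{LS}
There is $\ve(n)>0$ such that a complete $n$-dimensional K\"ahler manifold with non-negative Ricci curvature and asymptotic volume ratio at least $1-\ve(n)$ is biholomorphic to $\C^{n}$.
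\end{theorem}

Behind Theorem \ref{LS} is a local result of \cite{LS22}, proved by Ricci flow: under an almost non-negative Ricci curvature bound, a ball which is Gromov-Hausdorff close to a Euclidean ball contains a holomorphic chart of a definite size. For bisectional curvature this is due to Liu \cite{Liu16}.

The topological counterpart of this result needs no curvature bound. By the intrinsic Reifenberg theorem of Cheeger-Colding \cite[Appendix 1]{CC97}, bi-H\"older charts exist as soon as all small balls are Gromov-Hausdorff close to Euclidean ones. The Ricci curvature is used there only to verify this condition. To formulate the corresponding problem in K\"ahler geometry, write $m=2n$. Let $\B(w,r)$ denote a ball in $\R^{m}$, set $\B(r)=\B(0,r)$, and let $v_{m}$ be the volume of $\B(1)$. The distortion of a map $u$ from a metric space to $\R^{m}$ is
\[
\dis(u)=\sup_{y,y'}\big|\,|u(y)-u(y')|-d(y,y')\big|.
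\]

\begin{definition}\label{flat def}
A geodesic ball $B(x,r)$ with compact closure is $\ve$-flat if
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] there is a map $u:B(x,r)\to\B(r)$, not necessarily continuous, with $u(x)=0$, $\dis(u)\leq\ve r$ and $\ve r$-dense image;
\item[(ii)] $\vol(B(x,r))\leq(1+\ve)v_{m}r^{m}$.
\end{enumerate}
\end{definition}

\begin{question}\label{main question}
Do the results of Liu-Sz\'ekelyhidi hold without any curvature bound, if one assumes only that all balls are $\ve$-flat? In particular, is a K\"ahler manifold which is $(1+\ve)$-bi-Lipschitz to $\R^{2n}$ biholomorphic to $\C^{n}$?
\end{question}

We do not know a place where the question is stated in this form. Its hypotheses give no modulus of continuity for the metric or the complex structure, and they do not provide a plurisubharmonic function. We show that the answer is affirmative.

\subsection{Holomorphic charts}

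Our first result is local.

\begin{theorem}[Holomorphic Reifenberg Theorem]\label{local}
For any $n\geq1$ and $\eta>0$ there is $\ve=\ve(n,\eta)>0$ with the following property. Let $(M,\omega)$ be an $n$-dimensional K\"ahler manifold, $p\in M$ and $r>0$. Suppose that every ball $B(x,s)$ with $d(p,x)+s\leq r/\ve$ is $\ve$-flat. Then there is an injective holomorphic map
\[
f:B(p,r)\to\C^{n} \ \ \text{with} \ \ f(p)=0, \ \ \dis(f)\leq\eta r.
\]
\end{theorem}

\subsection{Uniformization}

For a complete manifold $M$ with a base point $o$, let $\O_{k}(M)$ be the space of holomorphic functions bounded by a multiple of $(1+d(o,\cdot))^{k}$.

\begin{theorem}[Uniformization]\label{global}
For any $n\geq1$ and $\delta\in(0,1)$ there is $\ve=\ve(n,\delta)>0$ with the following property. Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold in which every ball is $\ve$-flat. Then there are a biholomorphism $F:M\to\C^{n}$ and a constant $C$ such that
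\begin{equation}\label{growth}
C^{-1}d(o,y)^{1-\delta}\leq|F(y)|\leq Cd(o,y)^{1+\delta} \ \ \text{whenever $d(o,y)\geq C$}.
\end{equation}
Moreover, $\bigcup_{k}\O_{k}(M)=\C[F_{1},\ldots,F_{n}]$, and for all $k\geq0$,
\begin{equation}\label{dimension}
\binom{n+\lfloor k/(1+\delta)\rfloor}{n}\leq\dim\O_{k}(M)\leq\binom{n+\lfloor k/(1-\delta)\rfloor}{n}.
\end{equation}
\end{theorem}

By volume comparison and Colding's almost rigidity theorem \cite{Colding97}, all balls in Theorem \ref{LS} are $\ve'$-flat, where $\ve'\to0$ as the volume ratio tends to $1$. Hence Theorem \ref{global} contains Theorem \ref{LS}. It also gives the following.

\begin{corollary}\label{bilipschitz}
There is $\ve(n)>0$ such that a complete $n$-dimensional K\"ahler manifold $M$ is biholomorphic to $\C^{n}$ in each of the following cases.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $M$ is $(1+\ve(n))$-bi-Lipschitz homeomorphic to $\R^{2n}$.
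\item[(ii)] $M$ has a pole $o$, and its radial curvatures are bounded in absolute value by $K(d(o,\cdot))$, where $\int_{0}^{\infty}tK(t)\,dt\leq\ve(n)$.
\end{enumerate}
\end{corollary}

\subsection{Almost Euclidean ends}

In their proof of the positive mass theorem for K\"ahler manifolds, Hein-LeBrun \cite{HL16} showed that an asymptotically Euclidean K\"ahler manifold has a proper holomorphic map of degree one onto $\C^{n}$ (see also LeBrun \cite{LeBrun19}). They assume that the metric and its derivatives converge to the Euclidean ones at definite rates. Our last result shows that no rate and no derivative is needed. In fact, the metric need not converge.

\begin{theorem}\label{ends}
For any $n\geq2$ and $\delta\in(0,1)$ there is $\ve=\ve(n,\delta)>0$ with the following property. Let $(M,\omega)$ be a complete $n$-dimensional K\"ahler manifold. Suppose that for some $R_{0}>0$,
\begin{enumerate}\setlength{\itemsep}{1mm}
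\item[(i)] $B(o,R)$ is $\ve$-flat for all $R\geq R_{0}$;
\item[(ii)] $B(x,s)$ is $\ve$-flat whenever $d(o,x)\geq R_{0}$ and $s\leq d(o,x)/4$.
\end{enumerate}
Then there is a proper holomorphic map $F:M\to\C^{n}$ which is biholomorphic over the complement of a finite set. The remaining conclusions of Theorem \ref{global} hold for this $F$.
\end{theorem}

\begin{corollary}\label{ends corollary}
For $n\geq2$ there is $\ve(n)>0$ such that the following holds. Let $(M,g)$ be a complete $n$-dimensional K\"ahler manifold. Suppose that the complement of a compact smooth domain is diffeomorphic to the exterior of a ball in $\R^{2n}$, in such a way that
\[
(1-\ve(n))g_{\R^{2n}}\leq g\leq(1+\ve(n))g_{\R^{2n}}.
\]
Then $M$ is a proper modification of $\C^{n}$ at finitely many points.
\end{corollary}

\begin{remark}
The smallness of $\ve$ is essential to our method. We do not decide whether Corollary \ref{bilipschitz} (i) holds for an arbitrary bi-Lipschitz constant.
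\end{remark}

We prove Theorem \ref{local} by blowing up at the scale where holomorphic charts cease to exist, as Anderson \cite{Anderson90} does for the harmonic radius. The main task is to identify the complex structure of the limit. An argument of Besicovitch type (compare Burago-Ivanov \cite{BI95}) shows that distance coordinates almost commute with the Hodge star operator. Consequently, limits of holomorphic functions are harmonic. Their products are harmonic as well, which forces their differentials to be isotropic. This use of products appears in Chu-Deng-Hao-Li \cite[Section 4]{CDHL25} under non-negative bisectional curvature. We obtain an orthogonal complex structure on Euclidean space, and the K\"ahler condition shows that it is constant.

\medskip

Section \ref{preliminaries} contains notation and the known results that we use. In Section \ref{limit section}, we identify the limiting complex structure. Theorem \ref{local} is proved in Section \ref{local section}, and the global results in Section \ref{global section}. Section \ref{examples} gives examples which show the role of the hypotheses, and Section \ref{questions} lists two open questions.

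\section{Preliminaries}\label{preliminaries}

All K\"ahler manifolds are smooth and connected. A map into $\C^{n}$ is called biholomorphic over an open set $W$ if it restricts to a biholomorphism from the preimage of $W$ onto $W$.

\subsection{Charts}

\begin{definition}[$\eta$-Chart]
Let $B(x,r)$ have compact closure. An $\eta$-chart of radius $r$ at $x$ is an injective holomorphic map $f:B(x,r)\to\C^{n}$ with $f(x)=0$ and $\dis(f)\leq\eta r$.
\end{definition}

\begin{lemma}\label{chart lemma}
Let $f$ be an $\eta$-chart of radius $r$ at $x$, where $\eta\leq1/10$.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] The image of $f$ contains $\B((1-\eta)r)$.
\item[(ii)] Every holomorphic function $h$ on $B(x,r)$ satisfies
\[
\sup_{B(x,r/2)}|h-h(x)|\leq\frac{2}{3}\sup_{B(x,r)}|h-h(x)|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The image is open and contains $0$. Since $d(x,y)\leq|f(y)|+\eta r$, compact subsets of $\B((1-\eta)r)$ have compact preimage. So the image meets this ball in a relatively closed set, and (i) follows. For (ii), apply the Schwarz lemma to $h\circ f^{-1}-h(x)$ on $\B(9r/10)$, and note that $f(B(x,r/2))\subset\B(6r/10)$.
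\end{proof}

\begin{lemma}\label{euclid lemma}
There is $\eta_{0}=\eta_{0}(n)\in(0,1/100)$ such that every continuous map $h:\ov{\B}(1)\to\R^{m}$ with $h(0)=0$ and $\dis(h)\leq4\eta_{0}$ has the following properties.
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $|h-Q|\leq1/10$ for some orthogonal map $Q$.
\item[(ii)] If $h$ is harmonic in $\B(1)$, then $h|_{\B(1/2)}$ is a smooth embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
By polarization, $\langle h(w),h(w')\rangle=\langle w,w'\rangle+O(\eta_{0})$. Hence $h(e_{1}),\ldots,h(e_{m})$ is orthonormal up to $O(\eta_{0})$, and $h(w)=\sum_{a}w_{a}h(e_{a})+O(\eta_{0})$. This gives $|h-Q|\leq C(n)\eta_{0}$ for an orthogonal $Q$. If $h$ is harmonic, the interior gradient estimate gives $|dh-Q|\leq C(n)\eta_{0}$ on $\B(1/2)$.
\end{proof}

We fix this $\eta_{0}$ for the rest of the paper.

\subsection{Previous results}

We need three classical results from several complex variables. Let $J_{0}$ be the standard complex structure of $\C^{n}$.

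\begin{theorem}[cf. Hamilton \cite{Hamilton77}]\label{stability}
Let $J_{j}$ be integrable complex structures near $\ov{\B}(5)$ which converge smoothly to $J_{0}$. Then for large $j$ there are $J_{j}$-holomorphic maps $H_{j}:\B(5)\to\C^{n}$ which converge to the identity smoothly on compact sets.
\end{theorem}

We recall the short proof. For large $j$, the form $\sqrt{-1}\de_{j}\db_{j}|z|^{2}$ is K\"ahler with Ricci curvature tending to zero, and $(\B(5),J_{j})$ is Stein. H\"ormander's estimate with weight $|z|^{2}$ solves $\db_{j}v_{j}=\db_{j}z$ with $\|v_{j}\|_{L^{2}}\to0$. By interior elliptic estimates, $H_{j}=z-v_{j}$ is as required.

\begin{theorem}[Demailly \cite{Demailly82}]\label{L2}
Let $N$ be an $n$-dimensional K\"ahler manifold with a smooth plurisubharmonic exhaustion, and let $\varphi$ be a bounded smooth plurisubharmonic function on $N$. Let $v$ be a smooth $\db$-closed $(n,1)$-form, supported in the set where $\theta=\sqrt{-1}\de\db\varphi$ is positive, with $\int|v|_{\theta}^{2}\,\theta^{n}<\infty$. Then $v=\db\tau$ for a smooth $(n,0)$-form $\tau$ with
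\[
\left|\int_{N}\tau\wedge\ov{\tau}\right|\leq C(n)\,e^{\sup\varphi-\inf\varphi}\int|v|_{\theta}^{2}\,\theta^{n}.
\]
\end{theorem}

\begin{theorem}[Kohn-Rossi \cite{KR65}]\label{extension}
Let $N$ be a relatively compact domain with connected, smooth, strictly pseudoconvex boundary in a complex manifold of dimension at least two. Then every germ of a holomorphic function along $\de N$ extends holomorphically to $N$.
\end{theorem}

\subsection{Lipschitz maps}

Let $u$ be a Lipschitz map from an oriented $m$-manifold to an open ball in $\R^{m}$. For a smooth form $\beta$, we have $d(u^{*}\beta)=u^{*}d\beta$ weakly. If $u$ is proper and $\chi$ is continuous with compact support, then
\begin{equation}\label{degree formula}
\int u^{*}(\chi\,dw)=\deg(u)\int\chi\,dw,
\end{equation}
where $dw$ is the Euclidean volume form. Both facts follow by smoothing $u$.

\section{The limiting complex structure}\label{limit section}

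Let $(M_{j},J_{j},\omega_{j},x_{j})$ be pointed $n$-dimensional K\"ahler manifolds. Throughout this section we make two assumptions. The first is:

\begin{enumerate}
\item[(A)] There are $R_{j}\to\infty$ and $\ve_{j}$ with $\ve_{j}R_{j}\to0$ such that $B(x_{j},R)$ is $\ve_{j}$-flat for all $1\leq R\leq R_{j}$.
\end{enumerate}

Let $\hat{u}_{j}$ be a map on $B(x_{j},R_{j})$ as in Definition \ref{flat def}. Choose points $q_{j,a}$ with $|\hat{u}_{j}(q_{j,a})-R_{j}e_{a}/2|\leq2\ve_{j}R_{j}$, and define $u_{j}=(u_{j}^{1},\ldots,u_{j}^{m})$ on $B_{j}=B(x_{j},R_{j}^{1/3})$ by
\[
u_{j}^{a}(y)=d(q_{j,a},x_{j})-d(q_{j,a},y).
\]
Then $|u_{j}-\hat{u}_{j}|\leq C(\ve_{j}R_{j}+R_{j}^{-1/3})$ on $B_{j}$. Thus $u_{j}(x_{j})=0$, $\dis(u_{j})\to0$, and the images of $u_{j}$ become dense in every ball of $\R^{m}$. For a compact set $K\subset\R^{m}$ and large $j$, the set $u_{j}^{-1}(K)$ is compact and has uniformly bounded volume. Each $u_{j}^{a}$ is $1$-Lipschitz.

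Let $\Omega$ be either $\R^{m}$ or $\R^{m}\setminus\{0\}$. The second assumption is:

\begin{enumerate}
\item[(B)] For every compact $K\subset\Omega$ there is $r_{K}>0$ such that, for large $j$, every point of $u_{j}^{-1}(K)$ has $\eta_{0}$-charts of all radii at most $r_{K}$.
\end{enumerate}

\begin{proposition}\label{limit}
Assume (A) and (B). After passing to a subsequence and composing $u_{j}$ with a linear isometry $\R^{m}\to\C^{n}$, the following holds. For every open set $\Omega'\Subset\Omega$ and all large $j$, there are an open set $V_{j}\subset B_{j}$ and a diffeomorphism $\Psi_{j}:V_{j}\to\Omega'$ such that
\begin{enumerate}\setlength{\itemsep}{1mm}
\item[(i)] $\sup_{V_{j}}|\Psi_{j}-u_{j}|\to0$;
\item[(ii)] $(\Psi_{j})_{*}J_{j}\to J_{0}$ uniformly on $\Omega'$, with all derivatives;
\item[(iii)] for every compact $K\subset\Omega'$, we have $u_{j}^{-1}(K)\subset V_{j}$ for large $j$.
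\end{enumerate}
\end{proposition}

\begin{proof}
The proof has four steps.

\step{1}{After a reflection of $\R^{m}$ if necessary, $u_{j}$ has degree one, and every smooth compactly supported form $\beta$ on $\R^{m}$ satisfies}
\begin{equation}\label{star}
\|*u_{j}^{*}\beta-u_{j}^{*}(*\beta)\|_{L^{2}(B_{j})}\to0.
\end{equation}

For fixed $R$ and large $j$, the map $u_{j}$ is proper over $\B(R)$, and so it has a degree. We compute the degree at $u_{j}(y_{j})$, where $u_{j}(y_{j})$ converges to a point of $\Omega\cap\B(R)$. By (B), there is an $\eta_{0}$-chart $f_{j}$ at $y_{j}$ of a fixed radius $r$. By Lemma \ref{chart lemma} (i), the map
\[
z\mapsto\frac{2}{r}\Big(u_{j}\big(f_{j}^{-1}(rz/2)\big)-u_{j}(y_{j})\Big)
\]
is defined on $\ov{\B}(1)$. Its distortion is at most $2\eta_{0}+o(1)$, so it has degree $\pm1$ at $0$ by Lemma \ref{euclid lemma} (i). All preimages of $u_{j}(y_{j})$ lie within $o(1)$ of $y_{j}$, and hence in $f_{j}^{-1}(\B(r/2))$. Thus $u_{j}$ has degree $\pm1$. Passing to a subsequence and reflecting, we may assume that the degree is $1$.

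Write $u_{j}^{*}dw=D_{j}\,dV_{j}$. Since $|du_{j}^{a}|\leq1$, Hadamard's inequality gives $|D_{j}|\leq1$. Fix $R\geq1$ and $t>0$. Let $0\leq\chi\leq1$ be a cut-off function which equals $1$ on $\B(R)$ and is supported in $\B(R+t)$. By \eqref{degree formula} and (A), for large $j$,
\[
\begin{split}
\int_{u_{j}^{-1}(\B(R))}(1-D_{j})\,dV_{j}
\leq {} & \int\chi(u_{j})\,dV_{j}-\int\chi\,dw \\
\leq {} & (1+\ve_{j})v_{m}(R+2t)^{m}-v_{m}R^{m}.
\end{split}
\]
Letting $j\to\infty$ and then $t\to0$, we see that the left side tends to zero.

A matrix whose rows have length at most $1$ and whose determinant is close to $1$ is close to $\mathrm{SO}(m)$. Hence, over a compact set and outside a set of volume $o(1)$, the differential $du_{j}$ is within $o(1)$ of an orientation-preserving isometry. Since $du_{j}$ is uniformly bounded, \eqref{star} follows.

\step{2}{The charts converge, and their limits define orthogonal complex structures.}

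Fix $w\in\Omega$ and points $y_{j}$ with $u_{j}(y_{j})\to w$. By (B), we can choose $r>0$ such that $\ov{\B}(w,2r)\subset\Omega$ and, for large $j$, all points of $B(y_{j},r)$ have $\eta_{0}$-charts of all radii at most $r$. Let $f_{j}$ be such a chart of radius $r$ at $y_{j}$. Then $|f_{j}|\leq2r$. Iterating Lemma \ref{chart lemma} (ii) and using $2/3<2^{-1/2}$, we obtain
\[
|f_{j}(y)-f_{j}(y')|\leq C\,d(y,y')^{1/2} \ \ \text{for $y,y'\in B(y_{j},3r/4)$},
\]
where $C$ is independent of $j$. By the Arzel\`a-Ascoli argument, along a subsequence there is a continuous map $f:\ov{\B}(w,2r/3)\to\C^{n}$ such that
\[
f_{j}-f\circ u_{j}\to0 \ \ \text{uniformly on $u_{j}^{-1}(\ov{\B}(w,2r/3))$}.
\]
It satisfies $f(w)=0$ and $\dis(f)\leq\eta_{0}r$.

Let $h_{j}$ be a component $f_{j}^{a}$ or a product $f_{j}^{a}f_{j}^{b}$, and let $h$ be its limit. Since $M_{j}$ is K\"ahler, $h_{j}$ is harmonic. Caccioppoli's inequality with a Lipschitz cut-off function bounds $dh_{j}$ in $L^{2}(B(y_{j},3r/4))$, uniformly in $j$. For $\chi\in C_{c}^{\infty}(\B(w,2r/3))$, we use \eqref{star} and \eqref{degree formula} to compute
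\[
\begin{split}
0=\int dh_{j}\wedge*u_{j}^{*}d\chi
= {} & \int dh_{j}\wedge u_{j}^{*}(*d\chi)+o(1) \\
= {} & -\int h_{j}\,u_{j}^{*}(\Delta\chi\,dw)+o(1)
=-\int h\,\Delta\chi\,dw+o(1).
\end{split}
\]
By Weyl's lemma, all $f^{a}$ and all $f^{a}f^{b}$ are harmonic. Therefore
\begin{equation}\label{isotropic}
2\langle df^{a},df^{b}\rangle=\Delta(f^{a}f^{b})-f^{a}\Delta f^{b}-f^{b}\Delta f^{a}=0,
\end{equation}
where the Euclidean inner product is extended complex bilinearly.

By Lemma \ref{euclid lemma} (ii), $f$ is a smooth embedding on $W=\B(w,r/3)$. Thus $J=f^{*}J_{0}$ is an integrable complex structure on $W$. By \eqref{isotropic}, its $(1,0)$-forms are isotropic, which means that $J$ is orthogonal.

\step{3}{$J$ is constant, and does not depend on the chart.}

We first show that the differentials converge strongly. Now let $h_{j}$ be the real or imaginary part of some $f_{j}^{a}$, with limit $h$, and set $e_{j}=h_{j}-h\circ u_{j}$. Over $W$, the functions $e_{j}$ tend to zero uniformly, and $de_{j}$ is bounded in $L^{2}$. Take $0\leq\chi\in C_{c}^{\infty}(W)$ and put $\zeta_{j}=\chi(u_{j})e_{j}$. Then $\int\langle dh_{j},d\zeta_{j}\rangle\,dV_{j}=0$. Since $d*dh=0$, we also have by \eqref{star}
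\[
\int\langle u_{j}^{*}dh,d\zeta_{j}\rangle\,dV_{j}=\int d\zeta_{j}\wedge u_{j}^{*}(*dh)+o(1)=o(1).
\]
Subtracting the two identities gives
\[
\int\chi(u_{j})|de_{j}|^{2}\,dV_{j}=-\int e_{j}\langle de_{j},u_{j}^{*}d\chi\rangle\,dV_{j}+o(1)\to0.
\]

Fix a compact $K\subset W$. On $u_{j}^{-1}(K)$, outside a set of volume $o(1)$, we now know that $du_{j}$ is within $o(1)$ of an isometry and that $df_{j}=df\circ du_{j}+o(1)$. Since $J_{j}=(df_{j})^{-1}J_{0}\,df_{j}$ and $df$ is uniformly invertible on $K$, it follows that $du_{j}\circ J_{j}=J\circ du_{j}+o(1)$ there. Let $\omega=\langle J\cdot,\cdot\rangle$. The forms $\omega_{j}$ and $u_{j}^{*}\omega$ are uniformly bounded, and so
\begin{equation}\label{omega}
\|\omega_{j}-u_{j}^{*}\omega\|_{L^{2}(u_{j}^{-1}(K))}\to0.
\end{equation}
If $n\geq2$ and $\beta$ is a smooth $(m-3)$-form with compact support in $W$, then \eqref{degree formula}, \eqref{omega} and $d\omega_{j}=0$ give
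\[
\int\omega\wedge d\beta=\int u_{j}^{*}\omega\wedge u_{j}^{*}d\beta=\int\omega_{j}\wedge d(u_{j}^{*}\beta)+o(1)=o(1).
\]
Hence $d\omega=0$, which is automatic if $n=1$. So the Euclidean metric is K\"ahler with respect to $J$. Then $J$ is parallel, that is, constant.

Cover $\Omega$ by countably many balls $W_{\alpha}'$, each relatively compact in a ball $W_{\alpha}$ as in Step 2. Take a diagonal subsequence, so that the corresponding charts $f_{\alpha,j}$ converge to maps $f_{\alpha}$ for every $\alpha$. By \eqref{omega} and Step 1, the limiting forms agree on the overlaps. Since $\Omega$ is connected, they define a single constant orthogonal complex structure. After a linear isometry, it is $J_{0}$.

\step{4}{Construct $\Psi_{j}$.}

Each $f_{\alpha}$ is now a holomorphic embedding of $W_{\alpha}\subset\C^{n}$. For large $j$, the map
\[
\psi_{\alpha,j}=f_{\alpha}^{-1}\circ f_{\alpha,j}:u_{j}^{-1}(W_{\alpha}')\to\C^{n}
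\]
is defined, holomorphic and injective, and $\psi_{\alpha,j}-u_{j}\to0$ uniformly. For a smaller concentric ball $W''\Subset W_{\alpha}'$ and large $j$, the image of $\psi_{\alpha,j}$ meets $W''$ in a non-empty set which is open and relatively closed. Hence the image contains $W''$. It follows that the holomorphic maps $\psi_{\beta,j}\circ\psi_{\alpha,j}^{-1}$ are eventually defined on each compact subset of $W_{\alpha}'\cap W_{\beta}'$. They converge to the identity locally uniformly, and therefore smoothly.

Choose $\Omega'\Subset\Omega''\Subset\Omega$ and finitely many $\chi_{\alpha}\in C_{c}^{\infty}(W_{\alpha}')$ with $\sum_{\alpha}\chi_{\alpha}=1$ near $\ov{\Omega''}$. Extending each term by zero, define
\[
\Psi_{j}=\sum_{\alpha}\chi_{\alpha}(\psi_{\alpha,j})\,\psi_{\alpha,j}.
\]
In each of the coordinate systems $\psi_{\alpha,j}$, this map converges smoothly to the identity near $\ov{\Omega''}$. Thus on $u_{j}^{-1}(\Omega'')$ it is a local diffeomorphism, its image contains $\Omega'$, and $\Psi_{j}-u_{j}\to0$. If $\Psi_{j}(y)=\Psi_{j}(y')$ for two points of this set, then $u_{j}(y)-u_{j}(y')=o(1)$. So both points lie in one coordinate ball on which $\Psi_{j}$ is $C^{1}$-close to the identity, and $y=y'$. The set $V_{j}=u_{j}^{-1}(\Omega'')\cap\Psi_{j}^{-1}(\Omega')$ has the required properties.
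\end{proof}

\section{The holomorphic Reifenberg theorem}\label{local section}

In this section, we use a blow-up argument to arrange assumption (B).

\begin{proof}[Proof of Theorem \ref{local}]
We may assume that $r=1$ and $\eta\leq\eta_{0}$. Suppose that the theorem fails. Then there are $\ve_{j}\to0$ and $(M_{j},p_{j})$ satisfying the hypothesis with $\ve_{j}$, such that $p_{j}$ has no $\eta$-chart of radius $1$.

\step{1}{Choose the base points and the scales.}

Set $L_{j}=1/(2\ve_{j})$. For $x\in B(p_{j},L_{j})$, define
\[
\begin{split}
\ell_{j}(x)= {} & L_{j}-d(p_{j},x), \\
\rho_{j}(x)= {} & \sup\{s\leq L_{j}:\text{$x$ has $\eta$-charts of all radii at most $s$}\}.
\end{split}
\]
Holomorphic coordinates which are unitary at $x$ give $\eta$-charts of all small radii, locally uniformly in $x$. Since $B(p_{j},L_{j})$ has compact closure, $\rho_{j}$ has a positive lower bound, which depends on $j$. Also $\rho_{j}(p_{j})\leq1$. Hence
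\[
0<\mu_{j}:=\inf_{B(p_{j},L_{j})}\frac{\rho_{j}}{\ell_{j}}\leq2\ve_{j}.
\]
Choose $x_{j}$ with $\rho_{j}(x_{j})\leq2\mu_{j}\ell_{j}(x_{j})$, and put $s_{j}=\rho_{j}(x_{j})$. Then $s_{j}\leq2$ and $\ell_{j}(x_{j})/s_{j}\geq1/(4\ve_{j})$. For $y\in B(x_{j},\ell_{j}(x_{j})/2)$,
\[
\rho_{j}(y)\geq\mu_{j}\ell_{j}(y)\geq\frac{\mu_{j}\ell_{j}(x_{j})}{2}\geq\frac{s_{j}}{4}.
\]
Therefore $(M_{j},s_{j}^{-2}\omega_{j},x_{j})$ satisfies (A) with $R_{j}=\ve_{j}^{-1/2}$, and (B) with $\Omega=\R^{m}$ and $r_{K}=1/5$.

\step{2}{Construct a larger chart.}

We work with the rescaled metrics. Apply Proposition \ref{limit} with $\Omega'=\B(6)$, and then Theorem \ref{stability} to $(\Psi_{j})_{*}J_{j}$. For large $j$, the map $H_{j}$ is injective on $\B(4)$. So
\[
F_{j}=H_{j}\circ\Psi_{j}-H_{j}(\Psi_{j}(x_{j}))
\]
is holomorphic and injective on $B(x_{j},2)$, and $F_{j}-u_{j}\to0$ uniformly there. In particular, $\dis(F_{j})\leq\eta/2$ for large $j$. The restrictions of $F_{j}$ are then $\eta$-charts at $x_{j}$ of all radii in $[1/2,2]$. Charts of the smaller radii exist by the definition of $s_{j}$.

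Return to the original scale. Since $2s_{j}\leq4<L_{j}$, we conclude that $\rho_{j}(x_{j})\geq2s_{j}$. This contradicts $\rho_{j}(x_{j})=s_{j}>0$.
\end{proof}

\section{Uniformization and almost Euclidean ends}\label{global section}

In this section, $M$ is complete and non-compact. We prove Theorems \ref{global} and \ref{ends} together, using the following notion.

\begin{definition}[Weak Chart]
A weak $\eta$-chart at scale $R$ consists of an open set $U\supset B(o,3R/2)$ and a proper holomorphic map $f:U\to\B(2)$, such that $f(o)=0$, $\dis(Rf)\leq\eta R$, and $f$ is biholomorphic over $\{1/10<|z|<2\}$.
\end{definition}

Such a set $U$ is connected. Indeed, the preimage of the annulus is connected, and a component of $U$ which misses it would be a compact open subset of $M$. The map $f$ is surjective, because its image is an analytic subset of $\B(2)$ with interior points.

\subsection{Weak charts on almost Euclidean ends}

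\begin{proposition}\label{weak charts}
For $n\geq2$ and $\eta>0$ there is $\ve>0$ such that, under hypotheses (i) and (ii) of Theorem \ref{ends}, $M$ has a weak $\eta$-chart at every scale $R\geq R_{0}/\ve$.
\end{proposition}

\begin{proof}
Otherwise, after rescaling, there are $\ve_{j}\to0$ and manifolds $(M_{j},o_{j})$ which satisfy the hypotheses with $\ve=R_{0}=\ve_{j}$ and have no weak $\eta$-chart at scale $1$. Assumption (A) holds with $x_{j}=o_{j}$ and $R_{j}=\ve_{j}^{-1/2}$. If $d(o_{j},y)=t\geq2\ve_{j}$, then all balls $B(x,s)$ with $d(y,x)+s\leq t/8$ are $\ve_{j}$-flat. By Theorem \ref{local}, assumption (B) holds with $\Omega=\R^{m}\setminus\{0\}$. Following Siu-Yau \cite{SY77}, we construct functions as quotients of holomorphic $n$-forms.

\step{1}{Construct holomorphic $n$-forms.}

Fix a small $t>0$, and apply Proposition \ref{limit} with $\Omega'=\{t/4<|z|<6\}$. We identify $V_{j}$ with $\Omega'$ by $\Psi_{j}$. For $c\in\{4,5\}$, put
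\[
N_{j}(c)=B(o_{j},1)\cup\{z\in V_{j}:|z|<c\}.
\]
For large $j$, this is a relatively compact domain whose boundary is the sphere $\{|z|=c\}$, and $|z|^{2}$ is strictly $J_{j}$-plurisubharmonic on $V_{j}$. Moreover, $|u_{j}|<t/3$ on $N_{j}(5)\setminus V_{j}$.

Choose a smooth convex non-decreasing function $\lambda\geq0$ which is constant on $[0,t^{2}/4]$ and satisfies $\lambda(s)=s$ for $s\geq t^{2}$. Then $\varphi=\lambda(|z|^{2})$ extends by a constant to a smooth plurisubharmonic function on $N_{j}(5)$. We have $0\leq\varphi<25$, and $-\log(25-\varphi)$ is a plurisubharmonic exhaustion.

Let $\chi$ be a smooth function with $\chi=0$ for $|z|\leq t$, $\chi=1$ for $|z|\geq2t$, and $|d\chi|\leq2/t$. Write $z_{0}=1$ and $dz=dz_{1}\wedge\cdots\wedge dz_{n}$. For $0\leq a\leq n$, let $\sigma_{a}$ be the $(n,0)$-part of $\chi z_{a}\,dz$ with respect to $J_{j}$, extended by zero. Since $J_{j}\to J_{0}$ smooth ly on the annulus,
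\[
\limsup_{j\to\infty}\int|\db\sigma_{a}|_{\theta}^{2}\,\theta^{n}\leq C(n)\,t^{2n-2}, \ \ \text{where $\theta=\sqrt{-1}\de\db\varphi$}.
\]
Theorem \ref{L2} gives holomorphic $n$-forms $s_{a,j}$ on $N_{j}(5)$ with
\[
\limsup_{j\to\infty}\|s_{a,j}-z_{a}\,dz\|^{2}_{L^{2}(2t<|z|<5)}\leq C(n)\,t^{2n-2}.
\]
Now let $t=t_{j}$ tend to zero sufficiently slowly. Since $n\geq2$, interior elliptic estimates show that $s_{a,j}\to z_{a}\,dz$ smoothly on compact subsets of $\{0<|z|<5\}$.

\step{2}{Construct the weak chart.}

The quotients
\[
h_{j}=(s_{1,j}/s_{0,j},\ldots,s_{n,j}/s_{0,j})
\]
are eventually holomorphic near each compact subset of $\{0<|z|<5\}$, and converge smoothly to $z$ there. By Theorem \ref{extension}, the germ of $h_{j}$ along $\{|z|=4\}$ extends holomorphically to $N_{j}(4)$. For fixed $c>0$ and large $j$, the extension equals the quotient on the connected set $\{c\leq|z|\leq4\}$. On the rest of $N_{j}(4)$ it is bounded by $c+o(1)$, by the maximum principle, and so is $u_{j}$. As $c$ is arbitrary, $h_{j}-u_{j}\to0$ uniformly on $N_{j}(4)$.

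Set $f_{j}=h_{j}-h_{j}(o_{j})$ and $U_{j}=N_{j}(4)\cap f_{j}^{-1}(\B(2))$. For large $j$, the map $f_{j}:U_{j}\to\B(2)$ is proper, $U_{j}\supset B(o_{j},3/2)$, and $\dis(f_{j})\leq\eta$. The preimage of $\{1/10<|z|<2\}$ lies in the annulus $\{1/20\leq|z|\leq3\}$, near which $f_{j}$ converges smoothly to the identity. So $f_{j}$ is a weak $\eta$-chart at scale $1$, which is a contradiction.
\end{proof}

\subsection{From weak charts to a global map}

The construction below is the linearization of a sequence of contractions, as in Rosay-Rudin \cite{RR88} and Wold \cite{Wold05}. Chau-Tam \cite{CT06} used constructions of this kind for uniformization.

\begin{proposition}\label{basin}
For $n\geq1$ and $\delta\in(0,1)$ there is $\eta>0$ with the following property. Suppose that $M$ has weak $\eta$-charts $f_{l}:U_{l}\to\B(2)$ at the scales $2^{l}R$, $l\geq0$. If $n=1$, suppose also that every $f_{l}$ is biholomorphic. Then there is a proper holomorphic map $F:M\to\C^{n}$ which satisfies \eqref{growth} and is biholomorphic over the complement of a finite set. If every $f_{l}$ is biholomorphic, then so is $F$.
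\end{proposition}

\begin{proof}
We may assume that $R=1$ and $\eta\leq1/100$. Choose $\kappa\in(0,1/100]$ so that
\[
a=\tfrac{1}{2}-\kappa\geq2^{-1-\delta}, \ \ \ b=\tfrac{1}{2}+\kappa\leq2^{-1+\delta}.
\]

\step{1}{Estimate the transition maps.}

We have $U_{l}\subset B(o,3\cdot2^{l})\subset U_{l+1}$. There is a holomorphic map $T_{l}:\B(2)\to\B(2)$ with $f_{l+1}=T_{l}\circ f_{l}$. This is clear if $f_{l}$ is biholomorphic. Otherwise $n\geq2$, and we extend $f_{l+1}\circ f_{l}^{-1}$ from the annulus by Hartogs' theorem, using that $U_{l}$ is connected and $f_{l}$ is surjective. It satisfies $T_{l}(0)=0$ and
\[
\big|\,|T_{l}(z)-T_{l}(z')|-|z-z'|/2\,\big|\leq2\eta.
\]
By Montel's theorem, any sequence of such maps with $\eta\to0$ subconverges to one half of a unitary map. So if $\eta$ is small in terms of $n$ and $\kappa$, then $P_{l}=dT_{l}(0)$ has its singular values in $[a,b]$, and
\begin{equation}\label{transition}
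|T_{l}(z)|\leq b|z|, \ \ \ |T_{l}(z)-P_{l}z|\leq\kappa|z|^{2} \ \ \ \text{on $\B(1)$}.
\end{equation}

\step{2}{Define $F$.}

For $i\geq0$, define on $\B(1)$
\[
G_{l,i}=P_{l}^{-1}\cdots P_{l+i-1}^{-1}\circ T_{l+i-1}\circ\cdots\circ T_{l},
\]
with $G_{l,0}$ the identity. By \eqref{transition},
\[
|G_{l,i+1}(z)-G_{l,i}(z)|\leq\kappa\,a^{-i-1}b^{2i}|z|^{2}.
\]
Since $a-b^{2}>1/5$, the limit $G_{l}=\lim_{i}G_{l,i}$ exists and satisfies
\begin{equation}\label{G}
|G_{l}(z)-z|\leq|z|^{2}/20, \ \ \ G_{l}=P_{l}^{-1}G_{l+1}\circ T_{l}.
\end{equation}
By Cauchy's estimate, $\|dG_{l}-\mathrm{Id}\|\leq1/10$ on $\B(1/2)$, so $G_{l}$ is injective there. The sets $f_{l}^{-1}(\B(1))$ increase and exhaust $M$. By \eqref{G}, the formula
\[
F=P_{0}^{-1}\cdots P_{l-1}^{-1}\,G_{l}\circ f_{l} \ \ \text{on $f_{l}^{-1}(\B(1))$}
\]
defines a holomorphic map on $M$.

\step{3}{Verify the properties of $F$.}

If $2^{l-2}\leq d(o,y)<2^{l-1}$, then $1/5\leq|f_{l}(y)|\leq3/5$, and therefore
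\[
b^{-l}/6\leq|F(y)|\leq a^{-l}.
\]
This proves \eqref{growth}. In particular, $F$ is proper.

Suppose that $F(y)=F(y')$, where $d(o,y')\leq d(o,y)$ and $d(o,y)\geq1$. Choose $l$ with $2^{l-3}\leq d(o,y)<2^{l-2}$. Then $f_{l}(y)$ and $f_{l}(y')$ lie in $\B(1/2)$, where $G_{l}$ is injective, so they are equal. Since $|f_{l}(y)|>1/10$, we obtain $y=y'$. Thus every point outside $B(o,1)$ is alone in its fiber.

It follows that the critical set $Z$ of $F$ is compact. By the proper mapping theorem, $F(Z)$ is a compact analytic subset of $\C^{n}$, hence finite. Over the connected set $\C^{n}\setminus F(Z)$, the map $F$ is a finite covering, and some of its fibers are single points. So it is biholomorphic over this set.

If every $f_{l}$ is injective, then $F$ is injective on each of the sets $f_{l}^{-1}(\B(1/2))$, which increase to $M$. Then $Z$ is empty, and $F$ is a biholomorphism.
\end{proof}

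\subsection{Proofs of the global results}

\begin{proof}[Proof of Theorems \ref{global} and \ref{ends}]
In both cases $M$ is non-compact, because it contains $\ve$-flat balls of arbitrarily large radius. Let $\eta\leq1/100$ be given by Proposition \ref{basin}.

In Theorem \ref{global}, take $\ve=\ve(n,\eta/3)$ from Theorem \ref{local}. For every $R>0$, there is an $(\eta/3)$-chart $f$ of radius $3R$ at $o$. By Lemma \ref{chart lemma} (i), the restriction of $f/R$ to $f^{-1}(\B(2R))$ is a biholomorphic weak $\eta$-chart at scale $R$. In Theorem \ref{ends}, weak $\eta$-charts at all large scales are given by Proposition \ref{weak charts}. In either case, Proposition \ref{basin} produces the map $F$.

Every holomorphic function $h$ on $M$ has the form $H\circ F$ with $H$ entire; in Theorem \ref{ends} this uses Hartogs' theorem. If $h\in\O_{k}(M)$, then \eqref{growth} gives $|H(w)|\leq C(1+|w|)^{k/(1-\delta)}$, so $H$ is a polynomial of degree at most $k/(1-\delta)$. Conversely, every polynomial of degree at most $k/(1+\delta)$ pulls back to an element of $\O_{k}(M)$. This identifies the ring and proves \eqref{dimension}.
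\end{proof}

\begin{proof}[Proof of Corollary \ref{bilipschitz}]
In case (i), all balls are $C(n)\ve$-flat, and Theorem \ref{global} applies. In case (ii), let $Y$ be a Jacobi field along a unit speed geodesic from $o$, with $Y(0)=0$. In a parallel frame, the Jacobi equation gives
\[
\left|\frac{Y(t)}{t}-Y'(0)\right|\leq\int_{0}^{t}K(s)|Y(s)|\,ds\leq\ve\sup_{0<s\leq t}\frac{|Y(s)|}{s}.
\]
Hence $|Y(t)/t-Y'(0)|\leq\ve(1-\ve)^{-1}|Y'(0)|$. So $\exp_{o}$ is $(1+C\ve)$-bi-Lipschitz, and case (i) applies after decreasing $\ve$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ends corollary}]
The compact domain changes distances and volumes by bounded amounts, so $B(o,R)$ is $C(n)\ve$-flat for all large $R$. If $d(o,x)$ is large and $s\leq d(o,x)/4$, then minimizing geodesics between points of $B(x,s)$ stay in the end. So this ball is $C(n)\ve$-flat too, and Theorem \ref{ends} applies.
\end{proof}

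\section{Examples}\label{examples}

\subsection{The exponent $\delta$ cannot be zero}

For $\lambda>0$, consider the metric $(1+|z|^{2})^{\lambda-1}|dz|^{2}$ on $\C$. In geodesic polar coordinates it has the form $dr^{2}+\phi(r)^{2}d\vartheta^{2}$, where
\[
\phi'(r)=1+(\lambda-1)\frac{|z|^{2}}{1+|z|^{2}}.
\]
Hence it is $\max(\lambda,1/\lambda)$-bi-Lipschitz to the Euclidean plane. Every biholomorphism onto $\C$ is affine in $z$, and so grows like $r^{1/\lambda}$. Taking $\lambda$ close to $1$ from either side, we see that neither exponent in \eqref{growth} can be replaced by $1$.

\subsection{Modifications do occur}

For $n\geq2$, the form
\[
\frac{\sqrt{-1}}{2}\,\de\db\big(|z|^{2}+\log|z|^{2}\big)
\]
defines a complete K\"ahler metric on the blow-up of $\C^{n}$ at the origin. It satisfies the hypotheses of Theorem \ref{ends} for every $\ve>0$, and all its balls of sufficiently large radius are $\ve$-flat. Thus $F$ need not be biholomorphic in Theorem \ref{ends}, and the hypothesis of Theorem \ref{global} cannot be restricted to large balls.

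\subsection{The K\"ahler condition cannot be weakened to Hermitian}

We use the classical twistor structure on flat $\R^{6}=\C\times\C^{2}$. In coordinates $(z,w_{1},w_{2})$, put
\[
\zeta_{1}=w_{1}+z\ov{w}_{2}, \ \ \ \zeta_{2}=w_{2}-z\ov{w}_{1}.
\]
Then $|\zeta|^{2}=(1+|z|^{2})|w|^{2}$, and $(z,\zeta_{1},\zeta_{2})$ is a global coordinate system. We declare it to be holomorphic. The span of $dz,d\zeta_{1},d\zeta_{2}$ is isotropic, so the Euclidean metric is Hermitian, and all balls are $0$-flat.

Let $h\in\O_{3/2}$. For fixed $z$, Liouville's theorem gives $h=\alpha(z)+\beta(z)\cdot\zeta$. Taking $|w|=|z|\to\infty$, we obtain $|\beta(z)|\,|z|^{2}\leq C|z|^{3/2}$, and hence $\beta=0$. So every function in $\O_{3/2}$ depends only on $z$, and Theorem \ref{global} fails for $\delta=1/2$. Theorem \ref{local} fails as well, since the deduction of Theorem \ref{global} from it does not use the K\"ahler condition.

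\section{Further questions}\label{questions}

When $n=1$, Corollary \ref{bilipschitz} (i) holds for every bi-Lipschitz constant. Our blow-up argument needs a flat limit, and so it leaves the following open.

\begin{question}
Let $n\geq2$, and let $(M,\omega)$ be a K\"ahler manifold which is bi-Lipschitz homeomorphic to $\R^{2n}$. Is $M$ Stein? Is it biholomorphic to $\C^{n}$?
\end{question}

The topological Reifenberg theorem uses only condition (i) of Definition \ref{flat def}. In our proof, the volume bound is what gives \eqref{star}.

\begin{question}
Does Theorem \ref{local} remain true if the volume bound is removed from Definition \ref{flat def}?
\end{question}

\end{document}
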